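\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,tikz}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{A proof of Gr\"unbaum's conjecture on trees and co-trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every 3-connected planar graph has a spanning tree $T$ such that both $T$ and its co-tree, the complementary spanning tree of the dual graph, have maximum degree at most~3. This was conjectured by Gr\"unbaum in 1970. The best previous bound was~4. The proof is elementary and gives a polynomial-time algorithm.
\end{abstract}

\section{Introduction}

Let $T$ be a spanning tree of a plane graph $G$. The duals of the edges outside $T$ form a spanning tree of the dual graph $G^*$, called the \emph{co-tree} of $T$. Barnette~\cite{Bar} proved in 1966 that every 3-connected planar graph has a spanning tree of maximum degree at most~3. His theorem applies to $G$ and to $G^*$ separately. Gr\"unbaum~\cite[p.~1148]{Gru} conjectured in 1970 that the two trees can be chosen to be a tree and its co-tree.

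Biedl~\cite{Bie} used canonical orderings to find a tree and co-tree of maximum degree at most~5. Ortlieb and Schmidt~\cite{OS} lowered the bound to~4 using minimal Schnyder woods. Ortlieb then bounded the number of vertices of degree~4~\cite{Or2}. For 4-connected graphs he found a tree of maximum degree at most~3 whose co-tree has maximum degree at most~4~\cite{Or1}. To our knowledge, the conjecture was open even for 4-connected graphs. We prove it in full.

\begin{theorem}\label{thm:main}
Every 3-connected plane graph $G$ has a spanning tree $T$ such that both $T$ and its co-tree have maximum degree at most~$3$.

Moreover, given a face $F$ and an edge $vu$ on $F$, we can require that $vu\in T$, that $v$ is a leaf of $T$, and that $F$ is a leaf of the co-tree. Such a tree can be found in polynomial time.
\end{theorem}

Neither bound can be lowered to~2, since there are 3-connected planar graphs with no Hamiltonian path. The result extends to the larger class treated in~\cite{OS}. For a set $\sigma$ of three vertices on the outer face, a plane graph is \emph{$\sigma$-internally 3-connected} if adding a new vertex adjacent to the vertices of $\sigma$ makes it 3-connected.

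\begin{corollary}\label{cor:int}
Every $\sigma$-internally 3-connected plane graph has a spanning tree $T$ such that $T$ and its co-tree have maximum degree at most~$3$ and the outer face is a leaf of the co-tree.
\end{corollary}

\paragraph{Outline.}
The vertex--face incidence graph of $G$ is a quadrangulation in which every 4-cycle bounds a face. A tree and its co-tree amount to a choice of one diagonal in each quadrilateral. We work with the parts of this quadrangulation that are bounded by 6-cycles. These are the irreducible dissections of the hexagon studied by Fusy, Poulalhon and Schaeffer~\cite{FPS}. As in Barnette's proof, we use induction with conditions on the boundary.

The main step contracts neighbours of one boundary vertex to a single vertex $m$. This may create separating 4-cycles through $m$, each of which comes from a 6-cycle of the original graph. We empty these 4-cycles, solve the smaller problem, and then fill the 6-cycles by induction. Filling a 6-cycle uses more degree on its boundary than a single diagonal does. We therefore require the smaller solution to reserve one spare unit of degree, a \emph{token}, in every face at $m$. There are nine boundary conditions that together are closed under this step.

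\section{The inductive statement}

\subsection{Patches}

A \emph{patch} is a simple connected plane graph $Q$ such that the outer face is bounded by a 6-cycle, every inner face is bounded by a 4-cycle, and every 4-cycle bounds an inner face. The outer vertices are the \emph{corners}. They come with a labelling $(v_0,\dots,v_5)$ in cyclic order, either clockwise or counterclockwise, and their indices are taken modulo~6. The other vertices are \emph{inner}. A \emph{face} of a patch always means an inner face.

Patches are bipartite. A \emph{chord} is an edge between non-consecutive corners. A corner is \emph{thin} if it has degree~2. The following facts are immediate because every 4-cycle bounds a face.

\begin{itemize}
\item[(F1)] The part of a patch on and inside a 6-cycle is a patch.
\item[(F2)] A chord joins opposite corners. A patch has a chord if and only if it has no inner vertex, and it then consists of two faces.
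\item[(F3)] The corner $v_i$ is thin if and only if $v_{i-1}$ and $v_{i+1}$ have a common neighbour $z\ne v_i$. In that case $z$ is unique and $v_{i-1}v_iv_{i+1}z$ is a face. If moreover $Q$ is chordless, then $z$ is inner, and $Q-v_i$ is a patch with $z$ in place of $v_i$.
\item[(F4)] Let $v$ be a corner. List its neighbours $x_0,\dots,x_n$ in order through the interior, from one adjacent corner to the other. Write the faces at $v$ as
\[ f_k=v\,x_{k-1}\,w_k\,x_k\qquad(1\le k\le n). \]
If $x_a$ and $x_b$, with $a<b$, have a common neighbour $w\neq v$, then $b=a+1$ and $w=w_b$.
\end{itemize}
By (F2), if $v_5$ is not thin then neither $v_0v_3$ nor $v_1v_4$ is an edge.

A \emph{crossing} is a path of length~3 from $v_0$ to $v_3$ other than $v_0v_5v_4v_3$. We use two conditions on crossings.
\begin{itemize}
\item[$(X_1)$] Every crossing contains $v_1$.
\item[$(X_{12})$] Every crossing contains $v_1$ or $v_2$.
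\end{itemize}
If $v_0v_3$ is not an edge, then (F3) gives
\begin{equation}\label{eq:X}
(X_1)\quad\Longleftrightarrow\quad (X_{12})\text{ holds and $v_1$ is not thin.}
\end{equation}

\subsection{Decorations and guards}

A \emph{decoration} of a patch chooses one of the two diagonals in every face. In addition, each face may give one \emph{token} to one of its four vertices. The \emph{load} of a vertex is the number of chosen diagonals at it plus the number of tokens it receives. Two vertices are \emph{linked} if they lie in the same component of the graph of chosen diagonals.

Each corner $v_i$ will have a \emph{capacity} $c_i$. Let $v=v_i$ be a corner of capacity $0$ or $1$, and let $v_j$ be one of the two corners next to it. Use the notation of (F4) with $x_0=v_j$. We name three ways of decorating the face $f_k$:
\begin{center}
\begin{tabular}{lll}
form I: & diagonal $x_{k-1}x_k$, & token to $w_k$;\\
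form II: & diagonal $x_{k-1}x_k$, & token to $x_{k-1}$;\\
form III: & diagonal $v\,w_k$, & token to $x_k$.
\end{tabular}
\end{center}
A decoration satisfies the \emph{guard} $v_i\to v_j$ if
\begin{itemize}
\item $c_i=0$ and each of $f_1,\dots,f_n$ has form I or II, or
\item $c_i=1$, the face $f_1$ has form III, and each of $f_2,\dots,f_n$ has form I or II.
\end{itemize}

\subsection{The nine types}

Table~\ref{tab:types} defines nine \emph{types}. A patch is \emph{admissible} for a type if $v_0v_3$ is not an edge and the hypothesis in the table holds. A \emph{solution} of that type is a decoration such that:
\begin{itemize}
\item[(S1)] every inner vertex has load at most $3$, and every corner $v_i$ has load at most $c_i$;
\item[(S2)] every inner vertex is linked to a corner, and the listed links hold;
\item[(S3)] the listed guards are satisfied.
\end{itemize}
In the table, corners are denoted by their indices. For example, the links ``$15,\,24$'' mean that $v_1$ is linked to $v_5$ and $v_2$ to $v_4$. The link ``$135$'' means that $v_1,v_3,v_5$ are all linked. Type $A$ means any of $A_1,A_2,A_3$, and similarly for $B$ and $D$.

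\begin{table}[ht]
\centering
\begin{tabular}{cclllc}
\toprule
type & $c_0\,c_1\,c_2\,c_3\,c_4\,c_5$ & links & guards & hypothesis & successor\\
\midrule
$A_1$ & $0\ 2\ 1\ 1\ 1\ 1$ & $15,\,24$ & $0\to1,\ 4\to5$ & $v_5$ not thin & $B_1$\\
$A_2$ & $0\ 2\ 1\ 1\ 0\ 2$ & $135$ & $0\to1,\ 4\to5$ & $v_5$ not thin & $B_2$\\
$A_3$ & $1\ 1\ 1\ 1\ 0\ 2$ & $02,\,35$ & $0\to1,\ 4\to5$ & $v_1,v_5$ not thin & $B_2$\\
\midrule
$B_1$ & $0\ 1\ 1\ 1\ 1\ 2$ & $135$ & $0\to1,\ 1\to0$ & $(X_{12})$, no edge $v_1v_4$ & $A_3$\\
$B_2$ & $1\ 0\ 1\ 1\ 1\ 2$ & $02,\,35$ & $0\to1,\ 1\to0$ & $(X_{12})$, no edge $v_1v_4$ & $A_3$\\
\midrule
$C$ & $0\ 2\ 1\ 0\ 2\ 1$ & $15,\,24$ & $0\to1$ & none & $D_1$\\
\midrule
$D_1$ & $0\ 2\ 0\ 1\ 1\ 2$ & $135$ & $0\to1$ & $(X_1)$ & $D_2$\\
$D_2$ & $1\ 1\ 1\ 0\ 1\ 2$ & $15,\,24$ & $0\to1$ & $(X_1)$, no edge $v_1v_4$ & $D_3$\\
$D_3$ & $1\ 1\ 0\ 1\ 1\ 2$ & $04,\,13$ & $0\to1$ & $(X_1)$ & $D_2$\\
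\bottomrule
\end{tabular}
\caption{The nine types.}\label{tab:types}
\end{table}

\begin{proposition}\label{prop:main}
A patch that is admissible for one of the nine types has a solution of that type.
\end{proposition}

The last column of the table is used in the induction. Let $\tau$ be a type with capacities $c_i$, and let $\tau'$ be its successor, with capacities $c_i'$. Inspection of the nine rows shows the following.
\begin{itemize}
\item[(T1)] $(c'_0,\dots,c'_5)=(c_5-1,\ c_4,\ c_3,\ c_2,\ c_0+c_1-1,\ 2)$.
\item[(T2)] Replace every index $i$ by $5-i$ in the links of $\tau'$. If $c_0=1$, the result is the list of links of $\tau$. If $c_0=0$, the result links $0$ to $2$ or to $4$, and the links of $\tau$ are obtained from it by discarding the index $0$ and linking $1$ to $5$.
\item[(T3)] If $\tau$ is not of type $B$, then $(c_0,c_1)$ is $(1,1)$ or $(0,2)$.
\end{itemize}

\section{Deduction of the main results}

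\begin{proof}[Proof of Theorem~\ref{thm:main} from Proposition~\ref{prop:main}]
Let $R$ be the vertex--face incidence graph of $G$, embedded in the sphere in the natural way. Since $G$ is 3-connected, $R$ is a simple quadrangulation in which every 4-cycle bounds a face. This is classical; see~\cite{MS} and~\cite[Theorem~3.1]{FPS}. The faces of $R$ correspond to the edges $e$ of $G$, and the two diagonals of a face are $e$ and its dual $e^*$.

Let $vu'$ be the second edge of $F$ at $v$. Let $F_1$ and $F_2$ be the faces other than $F$ that contain $vu$ and $vu'$, respectively. They are distinct because $v$ has degree at least~3. Delete the edge $vF$ from $R$ and take the resulting hexagonal face as the outer face. This gives a patch with corners
\[ (v_0,\dots,v_5)=(v,\,F_1,\,u,\,F,\,u',\,F_2). \]
It has no edge $v_0v_3$, so it has a solution of type $C$. In the two remaining faces of $R$, choose the diagonals $vu$ and $FF_2$.

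For every edge $e$ of $G$ we have now chosen exactly one of $e$ and $e^*$. Let $T\subseteq G$ and $T^*\subseteq G^*$ be the resulting spanning subgraphs. By (S2) and the two added diagonals, both are connected. Together they have $|E(G)|=(|V(G)|-1)+(|V(G^*)|-1)$ edges. Hence both are trees, and $T^*$ is the co-tree of $T$.

By (S1), $v$ and $F$ have degree~1, each of $F_1,u,u',F_2$ has degree at most~2, and all other degrees are at most~3. The running time is discussed at the end of Section~\ref{sec:proof}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
Add a vertex $v$ in the outer face, adjacent to the three vertices of $\sigma$, and apply the preceding proof at $v$. Then $T-v$ is a spanning tree of the original graph. The three faces at $v$ are $F,F_1,F_2$, and they span two edges of $T^*$. The co-tree of $T-v$ is obtained by contracting these two edges. The contracted vertex is the outer face, and its degree is at most $1+2+2-4=1$.
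\end{proof}

\section{Contracting at a corner}\label{sec:contract}

Throughout this section, $Q$ is a chordless patch in which neither $v_1$ nor $v_5$ is thin. We use the notation of (F4) at $v_0$. Thus the neighbours of $v_0$ are $x_0=v_1,x_1,\dots,x_n=v_5$, and its faces are $f_k=v_0x_{k-1}w_kx_k$. By (F3),
\begin{equation}\label{eq:ends}
\text{among the $x_k$, only $x_0$ is adjacent to $v_2$, and only $x_n$ is adjacent to $v_4$.}
\end{equation}

\subsection{The reduced patch}

A \emph{gate} is a path $x_j\,y\,r\,v_2$ in which $j\ge1$ and $y,r$ are inner vertices. We select a subgraph $K$, an index $j$ and vertices $y,r$ in one of two ways.
\begin{itemize}
\item In the \emph{short reduction}, $K$ is the face $f_1$, and $j=1$, $y=w_1$, $r=v_1$. The vertex $y$ is inner by~\eqref{eq:ends}.
\item In the \emph{maximal reduction}, we choose a gate for which the 6-cycle $v_0v_1v_2\,r\,y\,x_j$ encloses as many faces as possible, and $K$ is the patch that this cycle bounds. If there is no gate, the maximal reduction is defined to be the short one.
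\end{itemize}
See Figure~\ref{fig}. In both cases, neither $r$ nor $v_3$ is among $x_j,\dots,x_n$.

Delete the vertices and edges of $K$ that are not on the path $v_0\,x_j\,y\,r\,v_2$. Then contract the edges $v_0x_j,\dots,v_0x_n$ to a single vertex $m$. The faces $f_{j+1},\dots,f_n$ become digons. By (F4), these digons account for all parallel edges, and every other face outside $K$ is still bounded by a 4-cycle. Merge the two edges of each digon. Finally, as long as some 4-cycle does not bound an inner face, delete everything strictly inside it. The result is a patch $Q'$, whose corners we label
\[ (v'_0,\dots,v'_5)=(m,\ v_4,\ v_3,\ v_2,\ r,\ y). \]

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.85]
\coordinate (v0) at (0,3);     \coordinate (v1) at (-5,1.5);
\coordinate (v2) at (-5,-1.5); \coordinate (v3) at (0,-2.6);
\coordinate (v4) at (5,-1.5);  \coordinate (v5) at (5,1.5);
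\coordinate (xj) at (-2,1.3);  \coordinate (y) at (-2.4,0);
\coordinate (r) at (-3.3,-1);  \coordinate (xa) at (-0.5,1.3);
\coordinate (w) at (-1.2,0.2); \coordinate (p) at (0,0);
\coordinate (s) at (1.1,-0.8); \coordinate (pp) at (2.2,0);
\coordinate (xb) at (2.2,1.3); \coordinate (ww) at (3.7,0.5);
\fill[black!15] (v0)--(v1)--(v2)--(r)--(y)--(xj)--cycle;
\fill[black!7] (v0)--(xa)--(p)--(s)--(pp)--(xb)--cycle;
\draw[thick] (v0)--(v1)--(v2)--(v3)--(v4)--(v5)--cycle;
\draw (v0)--(xj)--(y)--(r)--(v2);
\draw (v0)--(xa)--(p)--(s)--(pp)--(xb)--cycle;
\draw (xj)--(w)--(xa) (xb)--(ww)--(v5);
\foreach \a in {v0,v1,v2,v3,v4,v5,xj,y,r,xa,w,p,s,pp,xb,ww}
  \fill (\a) circle (2pt);
\node[above] at (v0) {$v_0$};  \node[left] at (v1) {$v_1=x_0$};
\node[left] at (v2) {$v_2$};   \node[below] at (v3) {$v_3$};
\node[right] at (v4) {$v_4$};  \node[right] at (v5) {$v_5=x_n$};
\node[left] at (xj) {$x_j$};   \node[left] at (y) {$y$};
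\node[below] at (r) {$r$};     \node[right] at (xa) {$x_{a_h}$};
\node[left] at (xb) {$x_{b_h}$}; \node[below left] at (p) {$p_h$};
\node[below] at (s) {$s_h$};   \node[below right] at (pp) {$p_{h-1}$};
\node at (-3.8,0.4) {$K$};     \node at (1.05,0.4) {$P_h$};
\end{tikzpicture}
\caption{A schematic view of a gate, the patch $K$, one piece $P_h$, and two free faces at $v_0$. The vertices $v_0,x_j,\dots,x_n$ are contracted to $m$.}\label{fig}
\end{figure}

\begin{lemma}\label{lem:shape}
The patch $Q'$ has the following properties.
\begin{itemize}
\item[(a)] $v'_0v'_3$ is not an edge.
\item[(b)] If $v_3$ is not thin in $Q$, then $v'_1v'_4$ is not an edge.
\item[(c)] If $Q$ satisfies $(X_1)$, then $v'_1$ is not thin.
\item[(d)] In the short reduction, $v'_5$ is not thin.
\item[(e)] In the maximal reduction, $Q'$ satisfies $(X_{12})$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from~\eqref{eq:ends}. For (b), an edge $v_4r$ would make $r\ne v_3$ a common neighbour of $v_2$ and $v_4$.

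For (c), suppose that $m$ and $v_3$ have a common neighbour $p\ne v_4$. Then $p$ is adjacent in $Q$ to some $x_k$ with $k\ge1$. So $v_0x_kp\,v_3$ is a crossing that avoids $v_1$, contrary to $(X_1)$.

For (d), a common neighbour of $m$ and $r=x_0$ is adjacent in $Q$ to $x_0$ and to some $x_k$ with $k\geq1$. By (F4) it equals $w_1=y$.

For (e), suppose that $m\,p\,s\,v_2$ is a crossing of $Q'$ with $p\ne v_4$ and $s\ne v_3$. Then $p$ is an inner vertex of $Q$, and the edge $mp$ comes from an edge $x_kp$ with $k\ge j$. If $s=v_1$, the reduction is short, and $(p,s)=(y,r)$ by the proof of~(d). Otherwise $s$ is inner and $x_k\,p\,s\,v_2$ is a gate. Its 6-cycle encloses $f_1$ and does not enter the interior of $K$, so it encloses all of $K$. By maximality it is the boundary of $K$, and again $(p,s)=(y,r)$. But $m\,y\,r\,v_2=v'_0v'_5v'_4v'_3$ is not a crossing.
\end{proof}

\subsection{The pieces}

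Let $p_0=v_4,p_1,\dots,p_\ell=y$ be the neighbours of $m$ in $Q'$, in order. Write the faces at $m$ as $g_h=m\,p_{h-1}\,s_h\,p_h$ for $1\le h\le\ell$. Among the indices $k\in\{j,\dots,n\}$, let $a_h$ be the largest for which $x_k$ is adjacent to $p_h$ in $Q$. Let $b_h$ be the smallest for which $x_k$ is adjacent to $p_{h-1}$. In the chosen order, the edges at $m$ come first from $x_n$, then from $x_{n-1}$, and so on. Together with~\eqref{eq:ends}, this gives
\begin{equation}\label{eq:order}
n=b_1\ge a_1\ge b_2\ge a_2\ge\dots\ge b_\ell\ge a_\ell\ge j .
\end{equation}

If $a_h=b_h$, then $g_h$, with $x_{a_h}$ in place of $m$, is a 4-cycle of $Q$ and hence a face of $Q$. Likewise, every face of $Q'$ that does not contain $m$ is a face of $Q$. We call all these faces \emph{ordinary}.

If $a_h<b_h$, let $P_h$ be the patch in $Q$ with corners
\[ (v_0,\ x_{a_h},\ p_h,\ s_h,\ p_{h-1},\ x_{b_h}). \]
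We call $P_h$ a \emph{piece}. Its last corner is not thin, since otherwise $p_{h-1}$ would be adjacent to $x_{b_h-1}$. Therefore \emph{every piece is admissible for $A_1$, for $A_2$ and for $C$}.

The piece $P_h$ consists of the faces $f_k$ with $a_h<k\le b_h$ and of the faces that lie inside the cycle $g_h$ after the contraction. Call a face $f_k$ with $k>j$ \emph{free} if it lies in no piece. The faces of $Q$ are then partitioned into the faces of $K$, the faces of the pieces, the free faces and the ordinary faces.

\subsection{Lifting a solution}

\begin{lemma}\label{lem:lift}
Assume that Proposition~\ref{prop:main} holds for all patches with fewer inner vertices than $Q$. Let $\tau$ be a type with successor $\tau'$. Let $Q'$ be obtained by the short reduction if $\tau$ is of type $B$, and by the maximal reduction otherwise. If $Q'$ has a solution of type $\tau'$, then $Q$ has a solution of type $\tau$.
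\end{lemma}

\begin{proof}
Fix a solution of $Q'$. The vertex $y$ is inner in $Q$, but not in $K$ or in any piece. So the induction hypothesis applies to these patches.

\medskip\noindent\emph{Step 1: the faces outside $K$.}
Ordinary faces keep their decoration from $Q'$. Each free face $f_k$ gets the diagonal $x_{k-1}x_k$ and gives its token to $x_{k-1}$.

The solution of $Q'$ satisfies the guard $m\to v_4$. So each $g_h$ has form I, II or III, and form III occurs exactly when $h=1$ and $c'_0=1$. If $g_h$ is not ordinary, decorate $P_h$ with a solution of the following type.
\begin{center}
\begin{tabular}{ccccl}
\toprule
form & load from $g_h$ on & type & capacities of & links in $P_h$\\
of $g_h$ & $(m;\,p_h,s_h,p_{h-1})$ & of $P_h$ & $(v_0,x_{a_h},p_h,s_h,p_{h-1},x_{b_h})$ & \\
\midrule
I & $(0;\,1,1,1)$ & $A_1$ & $(0,2,1,1,1,1)$ & $x_{a_h}x_{b_h},\ p_hp_{h-1}$\\
II & $(0;\,1,0,2)$ & $C$ & $(0,2,1,0,2,1)$ & $x_{a_h}x_{b_h},\ p_hp_{h-1}$\\
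III & $(1;\,1,1,0)$ & $A_2$ & $(0,2,1,1,0,2)$ & $x_{a_h}s_hx_{b_h}$\\
\bottomrule
\end{tabular}
\end{center}
In each case $P_h$ puts no more load on $p_h$, $s_h$ and $p_{h-1}$ than $g_h$ did.

\medskip\noindent\emph{Step 2: the faces of $K$.}
If $K=f_1$, give it form III at $v_0$ when $c_0=1$, and form I when $c_0=0$.

Otherwise $K$ comes from a gate, and we label its corners $(v_2,r,y,x_j,v_0,v_1)$. All edges of $Q$ at $v_1$ lie in $K$, so the last corner is not thin. Using (T3), take a solution of $K$ of type $A_1$ if $(c_0,c_1)=(1,1)$, and of type $A_2$ if $(c_0,c_1)=(0,2)$. The capacities of $(v_2,r,y,x_j,v_0,v_1)$ are then $(0,2,1,1,c_0,c_1)$.

In all cases, $K$ puts load at most $c_0$ on $v_0$, at most $1$ on each of $x_j$ and $y$, and none on $v_2$. It links $r$ to $v_1$, trivially so if $r=v_1$. It links $y$ to $v_0$ if $c_0=1$, and it links $v_1$ to $x_j$ if $c_0=0$.

\medskip\noindent\emph{Step 3: loads.}
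Inner vertices of $K$ and of the pieces have load at most~3. The vertex $v_0$ gets no load outside $K$. Each vertex of $Q'$ other than $m$ gets, from the faces outside $K$, at most its load in $Q'$. By (T1), this settles $v_2,v_3,v_4$ and the inner vertices of $Q'$. It also shows that $y$ has load at most $1+2=3$.

If $K$ comes from a gate, then $v_1$ has load at most $c_1$, and $r$ has load at most $2+c'_4=3$. If $K=f_1$, then $r=v_1$ has load at most $(1-c_0)+c'_4=c_1$.

It remains to consider $x_j,\dots,x_n$. By~\eqref{eq:order}, the interval $[j,n]$ is divided into consecutive \emph{blocks}: one block $[a_h,b_h]$ for each piece, and one block $[k-1,k]$ for each free face $f_k$. The piece or face of a block $[a,b]$ puts load at most $2$ on $x_a$ and at most $1$ on $x_b$, and ordinary faces put no load on $x_j,\dots,x_n$. The only exception arises when $g_1$ has form III. Then $c'_0=1$, and $x_{b_1}=x_n$ may receive one more unit.

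So a vertex between two blocks has load at most $1+2=3$. If $j<n$, the same bound holds for $x_j$, whose first unit comes from $K$. Finally, $v_5=x_n$ has load at most $1+c'_0=c_5$; here the first unit comes from the last block, or from $K$ if $j=n$. This proves (S1).

\medskip\noindent\emph{Step 4: links.}
Each block $[a,b]$ links $x_a$ to $x_b$. Hence $x_j$ and all ends of blocks are linked to $v_5$. By the table in Step~1, the two ends of every chosen diagonal of $Q'$ are linked in $Q$, where $m$ is read as $v_5$. So all links of $Q'$ persist.

For $1\le i\le5$, the corner $v'_{5-i}$ equals or is linked to $v_i$. If $c_0=1$, then also $v'_5=y$ is linked to $v_0$. If $c_0=0$, then $v_1$ is linked to $x_j$ and hence to $v_5$. By (T2), the links of $\tau$ hold, and in both cases $y$ is linked to a corner of $Q$.

Thus every corner of $Q'$, and hence every vertex of $Q'$, is linked to a corner of $Q$. The same now follows for the corners of $K$ and of the pieces, and therefore for their inner vertices. This proves (S2).

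\medskip\noindent\emph{Step 5: guards.}
Consider first the guard $v_0\to v_1$. The faces $f_1,\dots,f_j$ have the required forms. This holds by construction if $K=f_1$, and by the guard $4\to5$ of $K$ otherwise. Free faces have form II. The faces at $v_0$ in a piece $P_h$ have form I or II by the guard $0\to1$ of the piece. That guard is $v_0\to x_{a_h}$, so it has the correct direction.

Suppose that $\tau$ is of type $A$. We need the guard $v_4\to v_5$. The solution of $Q'$ is of type $B$, so it satisfies the guard $v_4\to m$, with the same capacity $c_4$. The first face of this guard is $g_1$. The other faces of $Q'$ at $v_4$ do not contain $m$, so they are ordinary and keep their form I or II. If $g_1$ is ordinary too, we are done. Otherwise $g_1$ is replaced by $P_1$, whose last two corners are $v_4,v_5$. There are two cases.
\begin{itemize}
\item If $c_4=0$, then $c'_0=1$, the face $g_1$ has form III at $m$, and $P_1$ has type $A_2$.
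\item If $c_4=1$, then $c'_0=0$. The face $g_1$ has form I at $m$, because form II would put load~2 on $v_4$. So $P_1$ has type $A_1$.
\end{itemize}
In both cases $v_4$ has capacity $c_4$ in $P_1$, and the guard $4\to5$ of $P_1$ gives the required forms.

Suppose that $\tau$ is of type $B$. We need the guard $v_1\to v_0$, whose first face is $K=f_1=v_0v_1y\,x_1$. For $B_1$, this face has diagonal $v_1x_1$ and gives its token to $y$, which is form III at $v_1$. For $B_2$, it has diagonal $v_0y$ and gives its token to $x_1$, which is form I at $v_1$. By Lemma~\ref{lem:shape}(d), $y$ is the only common neighbour of $m$ and $v_1$, so no face of $Q'$ contains both. Hence the other faces at $v_1$ are ordinary. They have form I or II by the guard $4\to5$ of $Q'$, which is $v_1\to y$ with capacity~$0$. This proves (S3).
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:proof}

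We use induction on the number of inner vertices, for all nine types at once. Let $Q$ be admissible for the type $\tau$.

\subsection*{Case 1: $Q$ has a chord}

The chord is $v_2v_5$ or $v_1v_4$. The chord $v_2v_5$ makes $v_1$ thin, which excludes $A_3$ and, by~\eqref{eq:X}, the types $D$. The chord $v_1v_4$ excludes the types $A$, $B$ and $D_2$. The remaining possibilities are solved below. An entry $ij/k$ means that the face has diagonal $v_iv_j$ and gives its token to $v_k$. An entry $ij$ means that it gives no token.
\begin{center}
\begin{tabular}[t]{ccc}
\toprule
\multicolumn{3}{c}{chord $v_2v_5$}\\
type & face $0125$ & face $2345$\\
\midrule
$A_1$ & $15/1$ & $24/3$\\
$A_2$ & $15/1$ & $35/2$\\
$B_1$ & $15/2$ & $35$\\
$B_2$ & $02/5$ & $35$\\
$C$ & $15/1$ & $24$\\
\bottomrule
\end{tabular}
\qquad
\begin{tabular}[t]{ccc}
\toprule
\multicolumn{3}{c}{chord $v_1v_4$}\\
type & face $0145$ & face $1234$\\
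\midrule
$C$ & $15/1$ & $24$\\
$D_1$ & $15/4$ & $13$\\
$D_3$ & $04/5$ & $13$\\
\bottomrule
\end{tabular}
\end{center}
This is the base of the induction. From now on, $Q$ is chordless.

\subsection*{Case 2: a corner listed in the following table is thin}

Let $v_i$ be the thin corner, and let $v_{i-1}v_iv_{i+1}z$ be its face. We solve $Q-v_i$ by induction with the indicated type, and decorate the removed face as shown. In rows 1--6, the vertex $z$ takes the place of $v_i$. In rows 7 and 8, the corners of $Q-v_3$ are relabelled $(v_2,z,v_4,v_5,v_0,v_1)$.
\begin{center}
\begin{tabular}{clccccl}
\toprule
row & $\tau$ & thin & type of $Q-v_i$ & diagonal & token & form of removed face\\
\midrule
1 & $A_1,A_2,C$ & $v_1$ & $\tau$ & $v_1z$ & $v_1$ & II at $v_0$\\
2 & $A_1,A_2,A_3$ & $v_3$ & $\tau$ & $v_3z$ & $z$ & II at $v_4$\\
3 & $B_1$ & $v_1$ & $D_1$ & $v_1z$ & $v_2$ & I at $v_0$, III at $v_1$\\
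4 & $B_2$ & $v_1$ & $D_1$ & $v_0v_2$ & $z$ & III at $v_0$, I at $v_1$\\
5 & $C$ & $v_4$ & $C$ & $v_4z$ & none & no guard applies\\
6 & $C$ & $v_5$ & $C$ & $v_5z$ & $z$ & II at $v_0$\\
7 & $D_1$ & $v_3$ & $A_2$ & $v_3z$ & none & no guard applies\\
8 & $D_3$ & $v_3$ & $A_1$ & $v_3z$ & none & no guard applies\\
\bottomrule
\end{tabular}
\end{center}

\emph{Admissibility.} Deleting $v_i$ adds no edge and changes only the degrees of $v_{i-1}$ and $v_{i+1}$. This settles rows 1, 2, 5 and 6; in row~2, recall that $v_0z$ cannot be a chord because $v_5$ is not thin. In rows 3 and 4, every crossing of $Q-v_1$ contains $v_2$ by $(X_{12})$, and hence contains $z$ by (F3). So $Q-v_1$ satisfies $(X_1)$. In rows 7 and 8, the last corner $v_1$ is not thin, by~\eqref{eq:X}.

\emph{Loads.} In rows 2 and 6, the vertex $z$ has capacity~1 in $Q-v_i$ and receives two more units. In the other rows it has capacity~2 and receives one more unit. The load of $v_i$ is at most $c_i$ in every row. The only other loads that increase are those of $v_2$ in rows 3 and 4 and of $v_0$ in row~4. Each rises from $0$ to $1$, which is its capacity in $\tau$. All remaining corners have capacity in $Q-v_i$ at most their capacity in $\tau$.

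\emph{Links.} Except in row 4, the links of $Q-v_i$ are those of $\tau$ with $z$ in place of $v_i$, and we add the diagonal $v_iz$. In row~4, the vertices $z,v_3,v_5$ are linked in $Q-v_1$, and we add $v_0v_2$. So (S2) holds.

\emph{Guards.} These follow from the guards of $Q-v_i$ and the last column of the table. In rows 7 and 8, the guard $4\to5$ of the relabelled patch is the required guard $v_0\to v_1$.

\subsection*{Case 3: $\tau=C$, Case 2 does not apply, and $(X_1)$ fails}

Let $v_0\,x\,w\,v_3$ be a crossing with $x\ne v_1$. None of $v_1,v_5,v_4$ is thin. By (F3), these three facts give $w\ne v_2$, $w\ne v_4$ and $x\ne v_5$, respectively. So $x$ and $w$ are inner vertices. The crossing divides $Q$ into two patches, with corners
\[ (v_0,v_1,v_2,v_3,w,x)\qquad\text{and}\qquad(v_0,x,w,v_3,v_4,v_5). \]
Both are admissible for $C$. Combine their solutions of type $C$. The load of $x$ is at most $1+2$, the load of $w$ is at most $2+1$, and $v_0$ and $v_3$ have load~$0$. The corner $v_1$ is linked to $v_5$ through $x$, and $v_2$ is linked to $v_4$ through $w$. The two guards at $v_0$ together give the guard $v_0\to v_1$. So we have a solution of $Q$.

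\subsection*{Case 4: none of the previous cases applies}

If $\tau$ is of type $A$, then none of $v_1,v_3,v_5$ is thin, by admissibility and rows 1 and 2.

For every other type, $Q$ satisfies $(X_1)$. For $B$ this follows from rows 3 and 4 and~\eqref{eq:X}, for $C$ from Case~3, and for $D$ from admissibility. In particular $v_1$ is not thin. Nor is $v_5$ thin, since its face $v_4v_5v_0z$ would give a crossing $v_0z\,v_4v_3$ with $z$ inner.

So Section~\ref{sec:contract} applies to $Q$. Let $Q'$ be the short reduction if $\tau$ is of type $B$, and the maximal reduction otherwise. We check that $Q'$ is admissible for the successor $\tau'$. By Lemma~\ref{lem:shape}(a), it has no edge $v'_0v'_3$.
\begin{itemize}
\item If $\tau$ is of type $A$, then $\tau'$ is of type $B$. Its hypothesis holds by parts (e) and (b) of Lemma~\ref{lem:shape}.
\item If $\tau$ is of type $B$, then $\tau'=A_3$. Its hypothesis holds by parts (c) and (d).
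\item If $\tau$ is of type $C$ or $D$, then $\tau'$ is of type $D$. Parts (c) and (e), with~\eqref{eq:X}, show that $Q'$ satisfies $(X_1)$. If $\tau'=D_2$, then $\tau$ is $D_1$ or $D_3$. In that case $v_3$ is not thin, by rows 7 and 8, and part (b) shows that $v'_1v'_4$ is not an edge.
\end{itemize}
The patch $Q'$ has fewer inner vertices than $Q$, so it has a solution of type $\tau'$. By Lemma~\ref{lem:lift}, $Q$ has a solution of type $\tau$. This proves Proposition~\ref{prop:main}.\qed

\paragraph{Running time.}
The proof is a recursive algorithm. A call on a chordless patch makes recursive calls on patches whose sets of inner vertices are pairwise disjoint subsets of its own. At least one of its inner vertices ($z$, $x$ or $y$) belongs to none of these sets. Hence the total number of calls on chordless patches is at most the number of inner vertices of the initial patch. Calls on patches with a chord do not recurse. The work within a call consists of inspecting paths of length~3, cycles of length~4 and~6, and the regions they enclose, which takes polynomial time. This completes the proof of Theorem~\ref{thm:main}.

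\end{document}
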